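\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathop{\mathbf E}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Ack}{\mathrm{Ack}}
\newcommand{\eps}{\varepsilon}

\title{Local characterization gives effective testability\\ in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a prime $p$. Bhattacharyya, Fischer, Hatami, Hatami and Lovett showed that locally characterized affine-invariant properties of functions on $\F_p^n$ have proximity-oblivious testers. Neither their proof nor its extension by Tidor and Zhao bounds the rejection probability. We give an explicit bound for every such property and every $p$. If the forbidden patterns have at most $q$ points, then a function at distance more than $\eps$ from the property is rejected with probability at least $1/\Ack_{2q+1}(\lceil1/\eps\rceil+C)$, where $\Ack_s$ is the $s$th function in the Ackermann hierarchy. We also obtain bounds for infinite families of patterns of bounded complexity.

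The main ingredient is an effective inverse theorem for the Gowers norms of all orders in all characteristics. From it we derive a primitive recursive bound in the inverse theorem of Tao and Ziegler for non-classical polynomials.
\end{abstract}

\section{Introduction}

Property testing asks which global properties of a large object can be checked by inspecting it in a few random places. For affine-invariant properties of functions over a finite field, Bhattacharyya, Fischer, Hatami, Hatami and Lovett \cite{BFHHL} proved that a local characterization is all that is needed. Their theorem does not say how often the tester catches a bad function, and they raised the question of explicit bounds. We supply such bounds for all the properties that their theorem covers.

Throughout, $p$ is a fixed prime, $\F=\F_p$ and $V=\F^n$. We study functions $f:V\to[R]=\{1,\dots,R\}$ for a fixed $R$.

\subsection{Testability and Explicit Bounds}

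A function is \emph{$\eps$-far} from a property $\cP$ if every member of $\cP$ on the same space differs from it on more than an $\eps$ fraction of the points. An affine-invariant property is \emph{$q$-locally characterized} if it is defined by a finite list of forbidden affine patterns, each on at most $q$ points. Its \emph{natural test} chooses a random pattern from the list and a random affine placement of it, and rejects if $f$ displays the pattern there. This test never rejects a member of $\cP$.

Put $\Ack_2(m)=2^m$ and $\Ack_{s+1}(m)=\Ack_s^{(m)}(1)$, where the superscript denotes iteration. For $s\ge2$, let $\cE_s$ be the class of functions bounded above by a fixed iterate of $\Ack_s$.

\begin{theorem}\label{thm:local}
Let $q\ge3$ and let $\cP$ be a $q$-locally characterized affine-invariant property. There is a constant $C=C(\cP)$ such that the natural test rejects every function that is $\eps$-far from $\cP$ with probability at least $1/\Ack_{2q+1}(\lceil1/\eps\rceil+C)$.
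\end{theorem}

\subsection{An Effective Inverse Theorem}

The obstacle to such a bound has been the inverse theorem for the Gowers norms in low characteristic \cite{TZ}, whose known proofs are infinitary. We make it effective, along with the companion theorem on rank. Write $e(\theta)=e^{2\pi i\theta}$, and call a function \emph{bounded} if its modulus is at most $1$. Polynomials with values in $\R/\Z$ may be non-classical.

\begin{theorem}\label{thm:inverse}
For every $p$ and $k\ge1$ there is $B\in\cE_{k+1}$ such that the following hold.
\begin{enumerate}
\item[(a)] If $f:V\to\mathbb C$ is bounded and $\|f\|_{U^{k+1}}\ge1/M$, then $|\E_xf(x)e(-P(x))|\ge1/B(M)$ for some polynomial $P:V\to\R/\Z$ of degree at most $k$.
\item[(b)] If $P:V\to\R/\Z$ has degree at most $k$ and $\|e(P)\|_{U^k}\ge1/M$, then $P$ is a function of at most $B(M)$ polynomials of degree at most $k-1$.
\end{enumerate}
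\end{theorem}

\subsection{Formal Version of the Main Result}

Let $\Aff_\ell(V)$ be the set of affine maps $\F^\ell\to V$, with the uniform measure.

\begin{definition}[Constraints]
An \emph{induced affine constraint of size $m$} consists of distinct points $y_1,\dots,y_m\in\F^\ell$ and colors $c_1,\dots,c_m\in[R]$. Its \emph{density} in $f$ is the fraction of $A\in\Aff_\ell(V)$ with $f(Ay_i)=c_i$ for all $i$. A function is \emph{$\cA$-free} if every constraint in the family $\cA$ has density zero in it. A constraint has \emph{complexity at most $d$} if, for each $i$, the points other than $y_i$ can be covered by at most $d+1$ affine hyperplanes that miss $y_i$.
\end{definition}

This is the Cauchy--Schwarz complexity of the linear forms $(1,y_i)$, as used in \cite{BFHHL}. A constraint of size $m\ge2$ has complexity at most $m-2$. By passing to the affine hull of the points, we may assume $\ell<m$.

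For an infinite family, the bound involves a function that measures how large a constraint must be examined. The device is due to Alon and Shapira \cite{AS}.

\begin{definition}[Compactness function]
Fix $d$. A \emph{template of size $N$} consists of a set $Y$ with $|Y|\le N$, a set $\mathcal S$ of maps $\F^{d+1}\to Y$, and a list $L(b)\subseteq[R]$ for each $b\in Y$. It \emph{admits} a constraint if there is $u:\F^\ell\to Y$ such that $c_i\in L(u(y_i))$ for all $i$, and $u\circ B\in\mathcal S$ for all affine $B:\F^{d+1}\to\F^\ell$. Let $\kappa_\cA(N)$ be least such that each template of size $N$ that admits a member of $\cA$ admits one of size at most $\kappa_\cA(N)$.
\end{definition}

This number is finite, since there are finitely many templates of each size up to renaming. If $\cA$ is finite, then $\kappa_\cA$ is bounded by a constant.

\begin{theorem}[Main theorem]\label{thm:main}
Let $d\ge1$ and let $\cA$ be a possibly infinite family of induced affine constraints of complexity at most $d$. There is a function $D$, primitive recursive in $\kappa_\cA$, with the following property. If $f:V\to[R]$ is $\eps$-far from being $\cA$-free, then some member of $\cA$ of size at most $D(\lceil1/\eps\rceil)$ has density at least $1/D(\lceil1/\eps\rceil)$ in $f$.

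If $\kappa_\cA\in\cE_s$, then $D\in\cE_{s+2d+2}$. In particular, $D\in\cE_{2d+4}$ when $\cA$ is finite.
\end{theorem}

Thus $\cA$-freeness can be tested by reading $f$ on a random affine image of $\F^{D}$, where $D=D(\lceil1/\eps\rceil)$, and the rejection probability is at least $1/D$. Theorem~\ref{thm:local} is the case of a finite family with $d=q-2$, because every function in $\cE_s$ is at most $\Ack_{s+1}(m+C)$ for some $C$.

\subsection{Overview of Proofs}

We replace polynomial factors by \emph{layered factors}. These are systems of $\F$-valued functions in which the $(j+1)$-fold derivatives of the $j$th layer are determined by the lower layers. Every layer is $\F$-valued, so regularization needs only linear algebra over $\F$.

We start from a theorem of Gowers and Mili\'cevi\'c, valid for all $p$, which associates a $k$-linear form $\alpha$ to a function with large $U^{k+1}$ norm. In high characteristic one then symmetrizes $\alpha$ and integrates it. Symmetrization is the step that breaks down in low characteristic \cite{Mil24}, and we do not attempt it. Instead we form a dual function $F$ twisted by $\alpha$. The functions $F^p$ and $F(\cdot+s)\overline F$ have lower order, so by induction they are nearly determined by $k-1$ layers. What remains of $F$ is a $p$th root of unity $\omega^T$. We show that $T$ obeys the rule for a $k$th layer on most cubes, and then correct it to obey such a rule on all cubes.

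For testing, we lift a coarse factor to a random map into the atoms of a fine one. The number of values of the lift is bounded in terms of the coarse factor alone, so it can avoid all irregular atoms. The same lifting lemma converts layered factors into non-classical polynomials.

\subsection{Comparison with Previous Work}\label{sec:past}

The theorem of \cite{BFHHL} built on \cite{BGS,BFL}. Bhattacharyya and Bhowmick \cite{BB} treated non-prime fields. Tidor and Zhao \cite{TiZ} removed the bound on complexity and allowed linear-invariant properties. They note that their result is ineffective, as is that of \cite{BFHHL}, and attribute this to the inverse theorem.

Quantitative inverse theorems for $U^k$ are known when $p\ge k$ \cite{GM,Mil26}, when $k\le4$ \cite{Tid,GP}, and when $p=2$ and $k\le6$ \cite{Mil24}. In those ranges the known bounds are far better than ours. The general low characteristic case is stated as open in \cite{Mil24}, and we know of no earlier bound for it. This case is the usual one in testing, since a constraint on all of $\F^K$ has complexity $K(p-1)-1$.

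Our bounds are of Ackermann type, and we do not claim that they are close to the truth. Theorem~\ref{thm:inverse} makes effective the input singled out in \cite{TiZ}, but we have not tracked bounds through that paper. Theorem~\ref{thm:main} makes no claim about unbounded complexity or about properties that are only linear-invariant.

Several ideas are borrowed. Layered factors are a coordinate form of morphisms into the $p$-homogeneous nilspaces of Candela, Gonz\'alez-S\'anchez and Szegedy \cite{CGS}, and are related to the towers of extensions in \cite{HK,BTZ,JST}. Our correction step combines majority decoding \cite{AKKLR} with the tricube argument of Antol\'in Camarena and Szegedy \cite{ACS}. The passage from bias to exact structure follows Bogdanov and Viola \cite{BV}, Green and Tao \cite{GT09}, and Kaufman and Lovett \cite{KL}. The use of a maximal linear form to prove equidistribution comes from \cite{BFHHL}. So does the outline of the testing argument, which goes back to \cite{AFKS}.

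\subsection{Organization}

Section~\ref{sec:prep} collects the basic tools. Section~\ref{sec:equi} proves equidistribution and the lifting lemma. Theorem~\ref{thm:inverse} is proved in Section~\ref{sec:inv}, and Theorem~\ref{thm:main} in Section~\ref{sec:test}.

\section{Preparation}\label{sec:prep}

\subsection{Notation}

Put $\omega=e(1/p)$. We identify $\F$ with $\frac1p\Z/\Z$ when convenient, and $\F^\ell$ with $\{0,\dots,p-1\}^\ell$ when we speak of the \emph{weight} $|y|=\sum y_t$ or of the coordinatewise order. Complex conjugation is denoted by $\mathcal C$. Distances between distributions are in total variation.

Functions in $\cE_2$ are called \emph{elementary}, and we set $\cE_1=\cE_2$. Each $\cE_s$ is closed under sums, products and composition. If $g,h\in\cE_s$, then $m\mapsto g^{(h(m))}(m)$ lies in $\cE_{s+1}$, because $\Ack_s^{(t)}(m)\le\Ack_{s+1}(t+m)$. All growth functions are taken to be increasing and at least the identity. Constants and elementary functions may depend on $p$, $R$ and the fixed orders $d,j,k,K$, but never on $n$.

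\subsection{Derivatives and Polynomials}

Write $A=(x;h)=(x;h_1,\dots,h_K)$ for the map $y\mapsto x+\sum y_th_t$. For $T$ with values in an abelian group, put $\nabla_hT(x)=T(x)-T(x+h)$ and
\[
\nabla T(A)=\nabla_{h_1}\cdots\nabla_{h_K}T(x)=\sum_{v\in\{0,1\}^K}(-1)^{|v|}T(Av),\qquad \pi_T(A)=T(x)-\nabla T(A).
\]
Thus $\pi_T(A)$ involves only the vertices $Av$ with $v\ne0$. We say that $T$ is a \emph{polynomial of degree less than $K$} if $\nabla T$ vanishes on $\Aff_K(V)$. For $\F$-valued functions this is the usual degree. A nonzero $\F$-valued polynomial of degree at most $D$ is nonzero on at least a $p^{-D}$ fraction of the points.

Telescoping gives
\begin{equation}\label{eq:swap}
\pi_T(x;h')-\pi_T(x;h)=\sum_{i=1}^K\nabla T(x+h_i';h'_1,\dots,h'_{i-1},h_i-h_i',h_{i+1},\dots,h_K).
\end{equation}
For fixed $x$ and random $h,h'$, each cube on the right is uniform in $\Aff_K(V)$.

Given $A=(x;h)$ and $w\in V^K$, let $A_v=(Av;w_1-v_1h_1,\dots,w_K-v_Kh_K)$ for $v\in\{0,1\}^K$. For random $w$, this is a uniform cube based at $Av$. The vertex $A_vv'$ does not depend on $v_i$ when $v'_i=1$. Hence
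\begin{equation}\label{eq:tri}
\sum_{v}(-1)^{|v|}\pi_T(A_v)=0 .
\end{equation}

\begin{lemma}[cf.\ \cite{AKKLR}]\label{lem:rm}
Suppose $\nabla T(A)=0$ for all but an $\eta$ fraction of $A\in\Aff_K(V)$, where $K2^K\eta<1$. Then $T$ agrees with a polynomial of degree less than $K$ outside a set of measure $(K+1)\eta$.
\end{lemma}
\begin{proof}
By \eqref{eq:swap}, for each $x$ there is a value $T'(x)$ that $\pi_T(x;h)$ takes with probability at least $1-K\eta$. This gives the closeness. For any $A$, some $w$ satisfies $T'(Av)=\pi_T(A_v)$ for all $v$. Then \eqref{eq:tri} gives $\nabla T'(A)=0$.
\end{proof}

For $u:\F^\ell\to\F^m$ and a multi-index $y$, let $\nabla^y=\nabla_{e_1}^{y_1}\cdots\nabla_{e_\ell}^{y_\ell}$ and $\hat u(y)=\nabla^yu(0)$. On such functions $\nabla_h^p=0$. For $y\in\F^\ell$, the coefficient $\hat u(y)$ is $\pm u(y)$ plus a linear combination of the values $u(z)$ with $z<y$. So $u\mapsto\hat u$ is a bijection on maps $\F^\ell\to\F^m$. The degree of $u$ is at most $j$ exactly when $\hat u(y)=0$ for all $|y|>j$.

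\begin{lemma}[Integration]\label{lem:int}
Let $c:\Aff_K(V)\to\F^m$. Suppose that for each $B\in\Aff_{K+1}(V)$ there is $U_B:\F^{K+1}\to\F^m$ with $c(B\circ B')=\nabla U_B(B')$ for all $B'\in\Aff_K(\F^{K+1})$. Then $c=\nabla U$ for some $U:V\to\F^m$.
\end{lemma}
\begin{proof}
Any identity between $K$-fold derivatives that involves only a base point and $K+1$ directions holds for $c$. In particular, $c$ is symmetric in its directions, $\nabla_{h_0}c(\cdot\,;h_1,\dots,h_K)$ is symmetric in $h_0,\dots,h_K$, and
\begin{equation}\label{eq:add}
c(x;h+h',h_2,\dots,h_K)=c(x;h,h_2,\dots,h_K)+c(x+h;h',h_2,\dots,h_K).
\end{equation}
For a multi-index $y\in\Z_{\ge0}^n$ with $|y|\ge K$, choose $y'\le y$ with $|y'|=K$. Put $c_y=\nabla^{y-y'}c(\cdot\,;e^{y'})$, where $e^{y'}$ lists each basis vector $e_t$ exactly $y_t'$ times. By the symmetries, $c_y$ does not depend on $y'$. If some $y_t\ge p$, then $c_y=0$. To see this, choose $y'$ with $y'_t\ge1$ and use $\nabla_{e_t}^p=0$ locally, in the at most $K$ directions of $e^{y'}$.

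Define $U$ by $\hat U(y)=c_y(0)$ for $|y|\ge K$ and $\hat U(y)=0$ otherwise. For $|y'|=K$, the functions $\nabla^{y'}U$ and $c_{y'}$ both have coefficient $c_{y'+z}(0)$ at each $z$, so they are equal. Thus $c=\nabla U$ whenever the directions are basis vectors. Symmetry and \eqref{eq:add} extend this to all directions.
\end{proof}

\subsection{Inverse Theorems}

Recall that $\|f\|_{U^j}^{2^j}=\E_{A\in\Aff_j(V)}\prod_{v\in\{0,1\}^j}\mathcal C^{|v|}f(Av)$, and that these norms increase with $j$. If each $b_i$ is bounded and independent of $h_i$, then $j$ applications of Cauchy--Schwarz give
\begin{equation}\label{eq:box}
\Big|\E_{h\in V^j}g(h)\prod_{i=1}^jb_i(h)\Big|^{2^j}\le\E_{h^0,h^1\in V^j}\prod_{v\in\{0,1\}^j}\mathcal C^{|v|}g(h_1^{v_1},\dots,h_j^{v_j}).
\end{equation}
When $g(h)=u(x+\sum h_i)$, the right side is $\|u\|_{U^j}^{2^j}$.

\begin{lemma}[Counting lemma, \cite{GT10}]\label{lem:count}
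Let $y\in Y\subseteq\F^\ell$, and suppose that $Y\setminus\{y\}$ is covered by at most $j$ affine hyperplanes missing $y$. If $b_z$ is bounded for $z\ne y$, then $|\E_A\prod_{z\in Y}b_z(Az)|\le\|b_y\|_{U^j}$.
\end{lemma}
\begin{proof}
Choose affine functions $\phi_1,\dots,\phi_j$ that equal $1$ at $y$ and whose zero sets cover $Y\setminus\{y\}$. Replace $A$ by $A+\sum\phi_ih_i$ and apply \eqref{eq:box}.
\end{proof}

We quote two results. The first holds in every characteristic and is stated in this generality as Theorem 2 of \cite{Mil24}. Put $\Delta_af(x)=f(x+a)\overline{f(x)}$.

\begin{theorem}[Gowers and Mili\'cevi\'c \cite{GM}]\label{thm:gm}
For each $k\ge1$ there is an elementary function $\cF$ such that, if $f$ is bounded and $\|f\|_{U^{k+1}}\ge1/M$, then some multilinear $\alpha:V^k\to\F$ satisfies
\[
\Big|\E_{x,a}\Delta_{a_1}\cdots\Delta_{a_k}f(x)\,\omega^{\alpha(a)}\Big|\ge1/\cF(M).
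\]
\end{theorem}

\begin{theorem}[Tao and Ziegler \cite{TZ}]\label{thm:tz}
For $k\ge1$ and $\delta>0$ there is $c>0$ such that every bounded $f$ with $\|f\|_{U^{k+1}}\ge\delta$ satisfies $|\E fe(-P)|\ge c$ for some polynomial $P:V\to\R/\Z$ of degree at most $k$. Every polynomial of degree at most $k$ with $P(0)=0$ takes values in $p^{-k}\Z/\Z$.
\end{theorem}

Theorem~\ref{thm:tz} is used only in Section~\ref{sec:nonclassical}, and its constant $c$ enters none of our bounds.

\subsection{Layered Factors}

\begin{definition}[Layered factors]
A \emph{layered factor of height $d$} is a tuple $\Phi=(\Phi_1,\dots,\Phi_d)$ of maps $\Phi_j:V\to\F^{m_j}$, together with functions $\rho_j$, called \emph{rules}, such that
\begin{equation}\label{eq:rule}
\nabla\Phi_j(A)=\rho_j(\Phi_{<j}\circ A)\qquad\text{for all }A\in\Aff_{j+1}(V).
\end{equation}
Here $\Phi_{<j}=(\Phi_1,\dots,\Phi_{j-1})$, and the argument of $\rho_j$ is a function on $\F^{j+1}$. The \emph{complexity} is $|\Phi|=\sum m_j$. We view $\Phi$ as a map into $X_\Phi=\F^{|\Phi|}$ and call its fibers \emph{atoms}. A map $u:\F^\ell\to X_\Phi$ is \emph{consistent} if it obeys the same rules.
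\end{definition}

From now on, ``factor'' means layered factor. A classical polynomial of degree at most $j$ can be placed in layer $j$ with rule $0$. Over $\F_2$, the three lowest binary digits of the Hamming weight can be placed in layers $1,2,3$, although the third has degree $4$.

Translates of factors are factors. So is the \emph{join} of two factors, formed by concatenating them layer by layer. We say that $\Theta$ \emph{refines} $\Phi$ if $\Phi$ is a function of $\Theta$. We say that $\Phi$ is a \emph{subfactor} of $\Theta$ if each $\Theta_j$ extends the list $\Phi_j$. In that case we take the rules of $\Theta$ to include those of $\Phi$.

The coordinates of $\Phi$ are classical polynomials whose degrees are elementary in $|\Phi|$. Indeed, if the lower layers have degree at most $D$, then the right side of \eqref{eq:rule} has degree at most $p^{j+2}|\Phi|D$ in $A$, and the degree of $\Phi_j$ exceeds this by at most $j+1$.

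The \emph{free coordinates} of a map $u:\F^\ell\to X_\Phi$ are
\[
z(u)=\big(\hat u_j(y):1\le j\le d,\ |y|\le j\big).
\]
They lie in a vector space $Z_\ell$ of size at most $p^{|\Phi|p^\ell}$. A consistent $u$ is determined by $z(u)$, because $u_{<j}$ determines $u_j$ up to a polynomial of degree at most $j$. In particular, $u$ is determined by its values at points of weight at most $d$. The free coordinates of the restriction of $u$ to a coordinate subspace are those indexed by the points of that subspace.

\begin{lemma}\label{lem:weighted}
Let $\Theta$ have height less than $j$, and let $y\in\F^\ell$ have weight $j$. If $W$ is bounded and $b_z$ is bounded for $z\ne y$, then
\[
\Big|\E_AW(\Theta\circ A)\prod_{|z|\le j}b_z(Az)\Big|\le p^{|\Theta|p^\ell}\|b_y\|_{U^j}.
\]
\end{lemma}
\begin{proof}
The pattern $\Theta\circ A$ is determined by the values $\Theta(Az)$ with $|z|<j$. Split the average according to these values, and absorb the indicators into the $b_z$. The $j$ hyperplanes $\{z_t=c\}$ with $0\le c<y_t$ miss $y$ and cover every other point of weight at most $j$. Apply Lemma~\ref{lem:count}.
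\end{proof}

\section{Equidistribution of Regular Factors}\label{sec:equi}

\begin{definition}[Regularity]
A factor $\Phi$ is \emph{$r$-regular} if $\|\omega^{\lambda\cdot\Phi_j}\|_{U^j}\le1/r$ for every $j$ and every nonzero $\lambda\in\F^{m_j}$.
\end{definition}

\begin{theorem}[Equidistribution]\label{thm:equi}
For each $d$ there is an elementary function $\cF_0$ with the following property. Let $\Phi$ be an $\cF_0(M)$-regular factor of height $d$, and let $|\Phi|,\ell,1/\tau\le M$.
\begin{enumerate}
\item[(a)] For uniform $A\in\Aff_\ell(V)$, the law of $z(\Phi\circ A)$ is within $\tau$ of uniform on $Z_\ell$.
\item[(b)] Let $0\le\ell'\le\ell$. For all but a $\tau$ fraction of $A'\in\Aff_{\ell'}(V)$, conditioned on $A$ extending $A'$, the free coordinates indexed by $\F^\ell\setminus\F^{\ell'}$ have a joint law within $\tau$ of uniform.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose $\Phi$ is $r$-regular. Consider a nonzero linear functional of the free coordinates,
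\[
\phi(A)=\sum_{i,y'}\lambda_{i,y'}\cdot\widehat{\Phi_i\circ A}(y').
\]
Let $j$ be the highest layer that occurs. Let $y$ have largest weight subject to $\lambda_{j,y}\ne0$, and put $t=j-|y|\ge0$. Vectors of $V$ act on $A$ by translation, and Cauchy--Schwarz gives
\[
|\E_A\omega^{\phi(A)}|^{2^t}\le\big|\E_{A,h_1,\dots,h_t}\omega^{\nabla_{h_1}\cdots\nabla_{h_t}\phi(A)}\big|.
\]
Append the $h_i$ to $A$ to form $A^+\in\Aff_{\ell+t}(V)$. The exponent on the right is a function of $\Phi_{<j}\circ A^+$ plus
\[
\sum_{y'}\lambda_{j,y'}\cdot\widehat{\Phi_j\circ A^+}(y',1,\dots,1).
\]
This sum is a linear combination of values $\Phi_j(A^+z)$ with $|z|\le j$. The point $(y,1,\dots,1)$ has weight $j$ and coefficient $\pm\lambda_{j,y}$. By Lemma~\ref{lem:weighted},
\begin{equation}\label{eq:bias}
|\E_A\omega^{\phi(A)}|^{2^t}\le p^{|\Phi|p^{\ell+d}}/r.
\end{equation}
Fourier inversion on $Z_\ell$ now proves (a).

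For (b), let $\phi$ be a nonzero functional of the coordinates in question. Then
\[
\E_{A'}\big|\E[\omega^{\phi(A)}\mid A']\big|^2=\E\,\omega^{\phi(A_1)-\phi(A_2)},
\]
where $A_1,A_2$ are the restrictions of a uniform affine map on $\F^{2\ell-\ell'}$ to two coordinate subspaces that meet in $\F^{\ell'}$. The exponent is a nonzero functional on $Z_{2\ell-\ell'}$, so \eqref{eq:bias} applies to it. Markov's inequality, a union bound over $\phi$, and Fourier inversion complete the proof.
\end{proof}

We call $\Phi$ \emph{highly regular for $M$} if $|\Phi|\le M$ and $\Phi$ is $\cF(M)$-regular for a sufficiently large elementary function $\cF$. Each argument below makes finitely many demands on $\cF$, of the form that Theorem~\ref{thm:equi} should hold with $\ell$ and $1/\tau$ elementary in $M$. For such $\ell$, taking $\tau\le1/(2|Z_\ell|)$ shows that every element of $Z_\ell$ is attained. Hence \emph{every consistent map on $\F^\ell$ occurs as $\Phi\circ A$, with probability at least $1/(2|Z_\ell|)$.}

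\begin{corollary}\label{cor:extend}
Let $\Theta$ be a factor on some space, with $\Theta_{<j}$ highly regular. Let $\sigma_{<j}$ be a map on $V$ that is consistent with the rules of $\Theta_{<j}$. Then there is a map $U$ on $V$ with $\nabla U(A)=\rho_j(\sigma_{<j}\circ A)$ for all $A\in\Aff_{j+1}(V)$.
\end{corollary}
\begin{proof}
For $B\in\Aff_{j+2}(V)$, the consistent map $\sigma_{<j}\circ B$ equals $\Theta_{<j}\circ\tilde B$ for some affine $\tilde B$. Apply Lemma~\ref{lem:int} with $U_B=\Theta_j\circ\tilde B$.
\end{proof}

The point of the next lemma is that $N$ does not depend on $|\Theta|$.

\begin{lemma}[Lifting]\label{lem:lift}
Let $\Theta$ be a factor of height $d$ on some space, highly regular for some $M'$. Let $\Phi$ be a subfactor with $|\Phi|\le M$, and let $\varphi:V\to X_\Phi$ be consistent. There is a random consistent map $\sigma:V\to X_\Theta$, whose $\Phi$-coordinates equal $\varphi$, such that the following hold for an elementary function $N=N(M)$.
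\begin{enumerate}
\item[(i)] For each $x$, the remaining coordinates of $\sigma(x)$ are jointly uniform.
\item[(ii)] Always $|\sigma(V)|\le N$.
\item[(iii)] For each $B\subseteq X_\Theta$, we have $\Pr[\sigma(V)\cap B\ne\emptyset]\le N|B|/|X_\Theta|$.
\end{enumerate}
\end{lemma}
\begin{proof}
We build one layer at a time. Suppose $\sigma_{<j}$ is consistent and takes at most $N_{j-1}$ values, where $N_0=1$. Corollary~\ref{cor:extend} gives a solution $U$ of the rule for the coordinates of $\Theta_j$ outside $\Phi_j$. The right side of this rule takes at most $N_{j-1}^{p^{j+1}}$ values. Let $W_j$ be their span. After composing $U$ with a linear projection onto $W_j$, we may assume that $U$ takes values in $W_j$.

Put $\sigma_j=(\varphi_j,U+t_j)$, where $t_j$ is a new uniformly random constant vector. This preserves consistency and gives (i). Define
\[
N_j=N_{j-1}\,p^{\,2M+N_{j-1}^{p^{j+1}}},\qquad N=N_d.
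\]
Then (ii) holds.

For a value $b$ of the first $j$ layers, let $\beta(b)$ be the fraction of its completions in $X_\Theta$ that lie in $B$. Put $S_j=\sum_{b\in\sigma_{\le j}(V)}\beta(b)$. Condition on $\sigma_{<j}$. Above each of its values $b$, the pair $(\varphi_j,U)$ takes at most $p^M|W_j|$ values, and these are fixed before $t_j$ is drawn. Each of them contributes at most $p^M\beta(b)$ to $S_j$ in expectation. Therefore $\E S_j\le(N_j/N_{j-1})\E S_{j-1}$. Since $S_0=|B|/|X_\Theta|$ and $S_d=|\sigma(V)\cap B|$, this proves (iii).
\end{proof}

\section{Effective Inverse Theorems}\label{sec:inv}

\subsection{Self-correction}

We first turn an approximate rule into an exact one. The permitted error does not depend on the complexity of the factor, which is essential for the induction that follows.

\begin{lemma}\label{lem:correct}
Let $0<\eps\le2^{-K-5}/K$, and let $\Psi$ be highly regular for some $M\ge1/\eps$. Suppose $T:V\to\F$ satisfies $\nabla T(A)=\rho(\Psi\circ A)$ for all but an $\eps$ fraction of $A\in\Aff_K(V)$. Then there are $T':V\to\F$ and functions $\rho',\Gamma$ such that $\nabla T'(A)=\rho'(\Psi\circ A)$ for all $A\in\Aff_K(V)$, and $T=T'+\Gamma(\Psi)$ outside a set of measure $11K\eps$.
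\end{lemma}
\begin{proof}
Let $\tau\le\eps$ be small, with $1/\tau$ elementary in $M$. It will be fixed in the last step. Call $x$ \emph{typical} if Theorem~\ref{thm:equi}(b) holds at $x$ with $\ell'=0$ and $\ell=3K$. Write $\pi=\pi_T$.

\paragraph{Decoding at a point.}
Replace $\nabla T$ by $\rho$ on the right of \eqref{eq:swap}. This gives a function $\beta$ such that, for every $x$,
\begin{equation}\label{eq:beta}
\Pr_{h^1,h^2}\big[\pi(x;h^2)-\pi(x;h^1)=\beta(\Psi\circ(x;h^1,h^2))\big]\ge1-K\eps .
\end{equation}
Write $\beta=\beta(a,z^1,z^2,w^{12})$ in free coordinates. Here $a=\Psi(x)$, the block $z^i$ consists of the coordinates whose nonzero index involves only $h^i$, and $w^{12}$ consists of those whose index involves both.

Fix an atom $a$ that contains a typical point, and apply \eqref{eq:beta} at that point to the three pairs among $h^1,h^2,h^3$. It follows that
\[
\beta(a,z^1,z^2,w^{12})=\beta(a,z^1,z^3,w^{13})-\beta(a,z^2,z^3,w^{23})
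\]
with probability at least $1-3K\eps-\tau$ when all six blocks are independent and uniform. By averaging, fix $z^3,w^{13},w^{23}$, depending on $a$, without lowering this probability. The right side becomes $\nu(a,z^1)-\nu'(a,z^2)$. On the other atoms, define $\nu$ arbitrarily.

For every typical $x$, we now have
\[
\pi(x;h^1)+\nu(\Psi\circ(x;h^1))=\pi(x;h^2)+\nu'(\Psi\circ(x;h^2))
\]
with probability at least $1-4K\eps-2\tau\ge1-6K\eps$. Fixing $h^2$, we obtain a value $T^*(x)$ with
\begin{equation}\label{eq:decode}
\Pr_h\big[T^*(x)=\pi(x;h)+\nu(\Psi\circ(x;h))\big]\ge1-6K\eps .
\end{equation}
Put $T^*=0$ at atypical points.

For random $(x;h)$, the hypothesis and \eqref{eq:decode} give $T(x)-T^*(x)=(\rho-\nu)(a,z)$ except with probability $(6K+1)\eps+\tau$, where $(a,z)$ are the free coordinates of $\Psi\circ(x;h)$. At a further cost of $2\tau$, we may take $z$ uniform and independent of $x$. Fixing $z$ gives $T=T^*+\Gamma(\Psi)$ outside a set of measure $(6K+4)\eps$.

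\paragraph{Reducing the error.}
Suppose all the vertices of $A=(x;h)$ are typical. By \eqref{eq:tri} and \eqref{eq:decode},
\[
\nabla T^*(A)=\sum_v(-1)^{|v|}\nu(\Psi\circ A_v)
\]
with probability at least $1-2^K\cdot6K\eps>3/4$ over $w$. The right side is a function of $\Psi\circ(x;h,w)$. By Theorem~\ref{thm:equi}(b), for all but a $\tau$ fraction of $A$, its law is within $\tau$ of a law that depends only on $\Psi\circ A$. Let $\rho'(\Psi\circ A)$ be a most likely value under the latter law. Then
\begin{equation}\label{eq:almost}
\nabla T^*(A)=\rho'(\Psi\circ A)
\end{equation}
for all but a fraction $\tau_1=(2^K+1)\tau$ of $A$.

\paragraph{Removing the error.}
The right side of \eqref{eq:almost} is a polynomial in $A$ of degree at most $D$, where $D$ is elementary in $M$ and independent of $\tau$. Differentiating $D+1$ more times shows that a random $(K+D+1)$-fold derivative of $T^*$ vanishes except with probability $2^{D+1}\tau_1$. For small $\tau$, Lemma~\ref{lem:rm} gives a polynomial $T'$ of degree at most $K+D$ that agrees with $T^*$ outside a set of measure $\tau_2=(K+D+2)2^{D+1}\tau_1$.

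Choose $\tau$ so that also $\tau_2\le\eps$ and $2^K\tau_2+\tau_1<p^{-K-D}$. Then $\nabla T'(A)-\rho'(\Psi\circ A)$ is a polynomial of degree at most $K+D$ that is nonzero on less than a $p^{-K-D}$ fraction of the $A$. It therefore vanishes identically.
\end{proof}

\subsection{The Inverse Theorem for Layered Factors}

The next three statements are proved together.

\begin{theorem}\label{thm:layer}
For each $k\ge0$ there is $I_k\in\cE_{k+1}$ with the following property. If $f$ is bounded and $\|f\|_{U^{k+1}}\ge1/M$, then some factor $\Phi$ of height $k$ satisfies $|\Phi|\le I_k(M)$ and $\|\E[f|\Phi]\|_2\ge1/I_k(M)$.
\end{theorem}

\begin{lemma}[Bias implies structure]\label{lem:bias}
For each $k\ge1$ and each finite subgroup $H\le\R/\Z$ there is $L_k\in\cE_{k+1}$ with the following property. Let $\Theta$ have height $k-1$ and $|\Theta|\le M$. Suppose $S:V\to H$ satisfies $\nabla S(A)=\rho(\Theta\circ A)$ for all $A\in\Aff_{k+1}(V)$, and $\|e(S)\|_{U^k}\ge1/M$. Then $S$ is a function of a factor of height $k-1$ and complexity at most $L_k(M)$.
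\end{lemma}

\begin{lemma}[Regularization]\label{lem:reg}
For each $k\ge0$ and each growth function $\cF$ there is a function $G$ with the following property. If $\Theta$ has height $k$ and $|\Theta|\le M$, then for some $M'\in[M,G(M)]$ it has an $\cF(M')$-regular refinement of height $k$ and complexity at most $M'$. Any given $\cF(G(M))$-regular subfactor of $\Theta$ can be retained as a subfactor. If $\cF\in\cE_s$ with $s\ge2$, then $G\in\cE_{s+k}$.
\end{lemma}

Theorem~\ref{thm:layer} for a given $k$ has the usual consequence for that $k$.

\begin{corollary}\label{cor:approx}
There is $J\in\cE_{k+1}$ such that the following hold.
\begin{enumerate}
\item[(a)] Given at most $M$ bounded functions $f_i$, every factor of height $k$ and complexity at most $M$ is a subfactor of a factor $\Xi$ of height $k$ with $|\Xi|\le J(M)$ and $\|f_i-\E[f_i|\Xi]\|_{U^{k+1}}\le1/M$ for all $i$.
\item[(b)] If $g$ is bounded and $|\E ug|\le M\|u\|_{U^{k+1}}$ for all $u$, then $\|g-\E[g|\Xi]\|_2\le1/M$ for some $\Xi$ of height $k$ with $|\Xi|\le J(M^3)$, and hence for all its refinements.
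\end{enumerate}
\end{corollary}
\begin{proof}
While (a) fails for some $f_i$, apply Theorem~\ref{thm:layer} to $\frac12(f_i-\E[f_i|\Xi])$ and join the resulting factor to $\Xi$. This raises $\sum_i\|\E[f_i|\Xi]\|_2^2\le M$ by at least $I_k(2M)^{-2}$. For (b), apply (a) to $g$ with parameter $M^3$, and take $u=\overline{g-\E[g|\Xi]}$.
\end{proof}

For $k=0$ the only factor is trivial, and Theorem~\ref{thm:layer} and Lemma~\ref{lem:reg} are immediate. Let $k\ge1$, and assume all the statements for smaller values. Corollary~\ref{cor:approx} at height $k-1$, and regularization at height $k-1$ with an elementary growth function, then have bounds in $\cE_{k+1}$. The proofs of Lemma~\ref{lem:bias} and Theorem~\ref{thm:layer} compose a fixed number of these bounds with elementary functions, so they also give bounds in $\cE_{k+1}$.

\begin{proof}[Proof of Lemma~\ref{lem:bias}]
Fix $s\in V$, and let $\Theta^s$ be the join of the translates $\Theta(\cdot+ts)$ for $t\in\F$. For $A\in\Aff_k(V)$, the quantity $\nabla(\nabla_sS)(A)$ is a function of $\Theta^s\circ A$. Solve this relation for the value of $\nabla_sS$ at the vertex $A(1,\dots,1)$. Lemma~\ref{lem:weighted} then gives
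\[
|\E u\,e(\nabla_sS)|\le p^{Mp^{k+1}}\|u\|_{U^k}\qquad\text{for all }u.
\]
So Corollary~\ref{cor:approx}(b) at height $k-1$ applies to $e(\nabla_sS)$.

By Theorem~\ref{thm:layer} at height $k-1$, there is a conditional expectation $g=\E[e(S)|\Psi^0]$ with $\mu:=\E e(-S)g=\|g\|_2^2\ge I_{k-1}(M)^{-2}$. For random $s_1,\dots,s_r$ and each $x$, the average of $(e(-S)g)(x+s_i)$ has mean $\mu$ and variance at most $1/r$. So for some choice of the $s_i$,
\[
\Big\|\mu\,e(S)-\frac1r\sum_{i=1}^re(\nabla_{s_i}S)\,g(\cdot+s_i)\Big\|_2\le r^{-1/2}.
\]
Approximate each $e(\nabla_{s_i}S)$ to within $r^{-1/2}$ in $L^2$ by a function of a factor of height $k-1$. Join these factors with $\Theta$ and the translates $\Psi^0(\cdot+s_i)$, and refine the result to a highly regular factor $\Psi$ of height $k-1$. Then $e(S)$ is within $2r^{-1/2}/\mu$ in $L^2$ of a function of $\Psi$. Take $r$ to be a large constant multiple of $\mu^{-2}$ and round. We obtain $\Gamma:X_\Psi\to H$ such that $S_1=S-\Gamma(\Psi)$ vanishes outside a set of measure $2^{-k-4}$.

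We have $\nabla S_1(A)=\rho_1(\Psi\circ A)$ for all $A\in\Aff_{k+1}(V)$. For every $x$, with probability at least $7/8$ over $h$, the function $S_1$ vanishes at the other vertices of $(x;h)$. In that event $S_1(x)=\rho_1(\Psi\circ(x;h))$. By Theorem~\ref{thm:equi}(b), there is therefore $\Gamma_1$ such that $S_2=S_1-\Gamma_1(\Psi)$ vanishes outside a set of measure $\tau$. We choose $\tau$ with $2^{k+1}\tau<1/(2|Z_{k+1}|)$.

Now $\nabla S_2(A)$ is a function of $\Psi\circ A$, and it is nonzero with probability at most $2^{k+1}\tau$. Every consistent pattern has larger probability than this, so $\nabla S_2=0$ identically. Finally, each $x$ is the base of a cube whose other vertices avoid the support of $S_2$. Hence $S_2=0$, and $S$ is a function of $\Psi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reg}]
We maintain a factor $\Theta$ and a bound $m\ge|\Theta|$, initially $m=M$. If $\Theta$ is not $\cF(m)$-regular, choose $j$ and $\lambda\ne0$ with $\|\omega^{\lambda\cdot\Theta_j}\|_{U^j}>1/\cF(m)$. By Lemma~\ref{lem:bias} with $H=\frac1p\Z/\Z$, the function $\lambda\cdot\Theta_j$ is determined by a factor of height $j-1$. Join that factor to $\Theta$, and delete one coordinate of $\Theta_j$ in the support of $\lambda$. For each $i>j$, the new layers below $i$ determine the old ones. So the result is a factor, and it refines the previous one. Replace $m$ by $s_j(m)=m+L_j(m+\cF(m))$.

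A step in layer $j$ shortens that layer and leaves the higher layers unchanged. A run of steps in layers at most $j$, started with bound $m$, therefore has at most $m$ steps in layer $j$. By induction it terminates with bound at most $G_j(m)$, where
\[
G_0(m)=m,\qquad G_j(m)=(G_{j-1}\circ s_j)^{(m)}(G_{j-1}(m)).
\]
If $\cF\in\cE_s$, then $s_j\in\cE_{s+j-1}$, and so $G_j\in\cE_{s+j}$. Take $G=G_k$.

No chosen $\lambda$ is supported inside an $\cF(G(M))$-regular subfactor. So we can always delete a coordinate outside such a subfactor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:layer}]
Put $K=k+1$.

\paragraph{Twisted dual functions.}
For a multilinear form $\alpha:V^k\to\F$, call a function \emph{$\alpha$-dual} if it is an average of functions
\[
x\mapsto\E_{a\in V^k}\omega^{\alpha(a)}\prod_{i=1}^kb_i(x+a_i,a_{-i}),
\]
where the $b_i$ are bounded and $a_{-i}$ omits $a_i$. Translates of $\alpha$-dual functions are $\alpha$-dual, and their conjugates are $(-\alpha)$-dual.

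The product of an $\alpha$-dual and a $\beta$-dual function is $(\alpha+\beta)$-dual. Indeed, write the variable in the second function as $a+s$, and fix $s$. Each term of $\beta(a+s)-\beta(a)$ omits some $a_i$, so it can be absorbed into $b_i$.

If $F$ is $\alpha$-dual, then substituting $x=x'-\sum a_i$ and applying \eqref{eq:box} gives
\[
|\E uF|^{2^k}\le\Big|\E_{x,h}\Delta_{h_1}\cdots\Delta_{h_k}u(x)\,\omega^{\pm\alpha(h)}\Big|.
\]
For $\alpha=0$, the right side is $\|u\|_{U^k}^{2^k}$. In general it is at most $\|u\|_{U^{K}}^{2^k}$, by Cauchy--Schwarz in $h$.

Take $\alpha$ from Theorem~\ref{thm:gm}, and let $c$ be the lower bound there. Define
\[
F(x)=\E_a\omega^{\alpha(a)}\prod_{v\in\{0,1\}^k\setminus\{0\}}\mathcal C^{k-|v|}f\Big(x+\sum v_ia_i\Big).
\]
Then $F$ is $\alpha$-dual and $|\E(\mathcal C^kf)F|\ge c$. Thus $c^2\le\|F\|_2^2\le\|F\|_{U^K}$, and
\[
\mu:=\|F\|_{U^K}^{2^K}\ge c^{2^{K+1}}.
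\]

\paragraph{Sampling.}
Let $\gamma$ be a sufficiently small constant multiple of $c^{2^{K+1}}$, and put $r=\lceil\gamma^{-3}\rceil$. The function $Q(A)=\prod_v\mathcal C^{|v|}F(Av)$ on $\Aff_K(V)$ has mean $\mu$. By Chebyshev's inequality, there are $B_1,\dots,B_r\in\Aff_K(V)$ such that
\begin{equation}\label{eq:sample}
\Big|\frac1r\sum_iQ(A+B_i)-\mu\Big|\le\gamma
\end{equation}
for all but a $\gamma$ fraction of $A$. Let $\Sigma\subseteq V$ consist of $0$ and all the vertices $B_iv$. Define the vector $\mathbf F(x)=(F(x+s))_{s\in\Sigma}$.

\paragraph{Extracting a root of unity.}
We need the following fact. Suppose $\xi,\xi'$ are vectors with entries in the unit disc, $0<\beta\le1$, and
\[
|\xi_s\overline{\xi_t}-\xi'_s\overline{\xi'_t}|\le\beta^{2p},\qquad|\xi_s^p-(\xi_s')^p|\le\beta^{2p}\qquad\text{for all }s,t.
\]
Then $\|\xi-\omega^i\xi'\|_\infty\le3\beta$ for some $i$. If $\|\xi\|_\infty\le\beta$, this holds because $\|\xi'\|_\infty\le\sqrt2\beta$. Otherwise choose $t$ with $|\xi_t|>\beta$. Factoring $\xi_t^p-(\xi'_t)^p$ gives an $i$ with $|\xi_t-\omega^i\xi_t'|\le\beta^2$. Then $|\xi_s-\omega^i\xi_s'|\,|\xi_t|\le2\beta^2$ for every $s$, as required.

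The functions $F(\cdot+s)\overline{F(\cdot+t)}$ and $F(\cdot+s)^p$, for $s,t\in\Sigma$, are $0$-dual. Apply Corollary~\ref{cor:approx}(b) at height $k-1$ to each of them, take the join, and regularize. We obtain a factor $\Psi$ of height $k-1$, highly regular for some $M'\ge1/\gamma$, and a set $E$ of measure at most $\gamma$, with the following property. Outside $E$, each of these functions is within $\frac12(\gamma/3)^{2p}$ of its conditional expectation on $\Psi$.

In each atom $a$, choose a point outside $E$ and let $\xi^a$ be the value of $\mathbf F$ there. Put $\xi^a=0$ if there is no such point. By the fact above, there is $T:V\to\F$ with
\begin{equation}\label{eq:phase}
\|\mathbf F(x)-\omega^{T(x)}\xi^{\Psi(x)}\|_\infty\le\gamma\qquad\text{for }x\notin E.
\end{equation}

\paragraph{The new layer.}
Put $\eps=(2^K+1)\gamma$, and substitute \eqref{eq:phase} into \eqref{eq:sample}. For all but an $\eps$ fraction of $A$,
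\[
|\omega^{\nabla T(A)}W(\Psi\circ A)-\mu|\le\eps,\qquad\text{where }W(\Psi\circ A)=\frac1r\sum_i\prod_v\mathcal C^{|v|}\xi^{\Psi(Av)}_{B_iv}.
\]
The numbers $\mu\omega^t$ are at least $4\mu/p>2\eps$ apart. So for these $A$, the value $\nabla T(A)$ is determined by $\Psi\circ A$.

Lemma~\ref{lem:correct} now gives $T'$ and $\Gamma$, and $\Phi=(\Psi,T')$ is a factor of height $k$. The bounded function $\omega^{T'+\Gamma(\Psi)}\xi_0^{\Psi}$ is a function of $\Phi$. By \eqref{eq:phase}, its $L^1$ distance from $F$ is at most $\gamma+2(\gamma+11K\eps)\le c/2$. It therefore has correlation at least $c/2$ with $\mathcal C^kf$, and so $\|\E[f|\Phi]\|_2\ge c/2$. This completes the induction.
\end{proof}

\subsection{Non-classical Polynomials}\label{sec:nonclassical}

This subsection is not needed for testing. We apply the qualitative Theorem~\ref{thm:tz} on an auxiliary space to obtain an algebraic identity. The lifting lemma then transfers that identity to $V$ with effective bounds.

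\begin{lemma}\label{lem:nonclassical}
For each $k$ there is $B_k\in\cE_{k+1}$ such that every factor of height $k$ and complexity at most $M$ is a function of at most $B_k(M)$ polynomials $V\to\R/\Z$ of degree at most $k$.
\end{lemma}
\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Refine the first $k-1$ layers to a factor $\Phi$ that is highly regular for some $M_1$, where $M_1$ is bounded by an $\cE_{k+1}$ function of $M$. By induction, it suffices to treat one coordinate $T$ of the last layer. Let $\rho$ be its rule over $\Phi$.

On $V'=\F^{n'}$, use Corollary~\ref{cor:extend} to build a map $(\Phi',T')$ with the same rules, one layer at a time. After building a layer $j<k$, add to it a uniformly random polynomial map of degree at most $j$. For linearly independent $h_1,\dots,h_j$ and $\lambda\ne0$, this makes $\lambda\cdot\nabla\Phi_j'(x;h)$ uniform. Hence the expectation of $\|\omega^{\lambda\cdot\Phi_j'}\|_{U^j}^{2^j}$ is at most $p^{j-n'}$. By taking $n'$ large, we can make $\Phi'$ as regular as we wish.

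Since $\E_A\omega^{\nabla T'(A)-\rho(\Phi'\circ A)}=1$, Lemma~\ref{lem:weighted} gives $\|\omega^{T'}\|_{U^{k+1}}\ge p^{-M_1p^{k+1}}$. Theorem~\ref{thm:tz} gives a polynomial $P$ of degree at most $k$ such that $S=T'-P$ takes values in $p^{-k}\Z/\Z$ and $|\E e(S)|$ is bounded below independently of $n'$. Also $\nabla S(A)=\rho(\Phi'\circ A)$ on $\Aff_{k+1}(V')$. By Lemma~\ref{lem:bias}, $S$ is a function of a factor of height $k-1$ whose complexity is bounded independently of $n'$.

Join this factor with $\Phi'$ and regularize. For large $n'$, Lemma~\ref{lem:reg} lets us retain $\Phi'$. We obtain a highly regular factor $\Theta$ of height $k-1$, with subfactor $\Phi'$, such that $S=\theta(\Theta)$ for some $\theta$. Every consistent map $u:\F^{k+1}\to X_\Theta$ occurs in $\Theta$. Therefore
\[
\sum_{v\in\{0,1\}^{k+1}}(-1)^{|v|}\theta(u(v))=\rho(u_\Phi)
\]
for every such $u$, where $u_\Phi$ denotes its $\Phi'$-coordinates.

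Apply Lemma~\ref{lem:lift} with $\varphi=\Phi$ to obtain a consistent $\sigma:V\to X_\Theta$ with at most $N=N(M_1)$ values. The last identity shows that $T-\theta(\sigma)$ is a polynomial of degree at most $k$ on $V$.

In each layer of $\sigma$, at most $N$ coordinates suffice to distinguish the values of that layer. Keeping only these gives a factor of height $k-1$ and complexity at most $kN$ that determines $\sigma$. By induction, $T$ is a function of at most $1+B_{k-1}(kN)$ polynomials of degree at most $k$. This bound does not involve $|\Theta|$ or the constant in Theorem~\ref{thm:tz}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
For (a), take $\Phi$ from Theorem~\ref{thm:layer}. By Lemma~\ref{lem:nonclassical}, $\E[f|\Phi]$ is a bounded function of $b\le B_k(I_k(M))$ polynomials, which we may take to have values in $p^{-k}\Z/\Z$. Expand this function in the characters of $(p^{-k}\Z/\Z)^b$. Some integer combination $P$ of the polynomials then satisfies $|\E fe(-P)|\ge I_k(M)^{-2}p^{-kb}$.

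For (b), apply Lemma~\ref{lem:bias} to $P-P(0)$ with $\Theta$ trivial, and then apply Lemma~\ref{lem:nonclassical} at height $k-1$.
\end{proof}

\section{Property Testing}\label{sec:test}

\subsection{A Decomposition Theorem}

For $f:V\to[R]$, let $f^c$ be the indicator of the color $c$. Put $f_\Phi^c=\E[f^c|\Phi]$, and let $f_\Phi=(f_\Phi^c)_{c\in[R]}$, regarded as a function into Euclidean space. The \emph{energy} $\|f_\Phi\|_2^2$ lies in $[0,1]$. Passing to a refinement $\Theta$ raises it by $\|f_\Theta-f_\Phi\|_2^2$.

\begin{theorem}\label{thm:decomp}
For each $d\ge1$ and each growth function $\cH$ there is a function $D_0$ with the following property. Given $f:V\to[R]$ and an integer $M_0\ge1$, there are integers $M_0\le M\le M'\le D_0(M_0)$ and factors $\Phi,\Theta,\Xi$ of height $d$, each a subfactor of the next, such that
\begin{enumerate}
\item[(i)] $|\Phi|\le M$, $|\Theta|\le M'$, and $\Theta$ is $\cH(M')$-regular;
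\item[(ii)] $\|f_\Theta-f_\Phi\|_2^2\le1/M_0$;
\item[(iii)] $\|f_\Xi-f_\Theta\|_2^2\le1/\cH(M)$;
\item[(iv)] $\|f^c-f_\Xi^c\|_{U^{d+1}}\le1/\cH(M')$ for every $c$.
\end{enumerate}
The function $D_0$ is primitive recursive in $\cH$. If $\cH\in\cE_s$ with $s\ge2$, then $D_0\in\cE_{s+2d+2}$.
\end{theorem}
\begin{proof}
Let $G$ be the bound in Lemma~\ref{lem:reg} for $\cH$, and let $J$ be the bound in Corollary~\ref{cor:approx}, both at height $d$. Put
\[
g(m)=G(J(R+\cH(m))),\qquad B(m)=g^{(\cH(m))}(m).
\]
Suppose $|\Phi|\le M$ and $\Phi$ is $\cH(B(M))$-regular. Start with $\Theta=\Phi$ and $M'=M$. Corollary~\ref{cor:approx}(a) gives $\Xi$ satisfying (iv). If (iii) fails, regularize $\Xi$ to obtain a new $\Theta$ and a new $M'$, at most $g$ of the old one, and repeat. Each repetition raises the energy of $\Theta$ by more than $1/\cH(M)$. So we stop after at most $\cH(M)$ repetitions, with $M'\le B(M)$. The regularity assumed of $\Phi$ allows us to retain it as a subfactor throughout. This achieves (i), (iii) and (iv).

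Run this procedure first with $\Phi$ trivial and $M=M_0$. If (ii) fails, apply Lemma~\ref{lem:reg} to $\Theta$ with the growth function $\cH\circ B$, and start again with the result as the new $\Phi$. The energy of $\Phi$ rises by more than $1/M_0$, so there are at most $M_0$ restarts.

All the bounds are obtained from $\cH$ and fixed primitive recursive functions by composition and iteration. If $\cH\in\cE_s$, then $g\in\cE_{s+d}$ and $B\in\cE_{s+d+1}$. A restart has a bound in $\cE_{s+2d+1}$, and so $D_0\in\cE_{s+2d+2}$.
\end{proof}

\subsection{Proof of Testability}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f$ be $\eps$-far from being $\cA$-free.

\paragraph{Preliminaries.}
Put $\kappa(m)=\kappa_\cA(m)+m$, and let $N$ be the function in Lemma~\ref{lem:lift} at height $d$. Set
\[
\zeta=\frac{\eps}{8R},\qquad M_0=\lceil64R/\eps^2\rceil,\qquad\cH(m)=\cF(\kappa(N(m))),
\]
where $\cF$ is a sufficiently large elementary function. If $\kappa_\cA\in\cE_s$, then $\cH\in\cE_s$.

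\paragraph{Decomposing by regular factors.}
Apply Theorem~\ref{thm:decomp}. Write $X=X_\Theta$ and $k=\kappa(N(M))$, so that $k\ge N(M)\ge M\ge1/\zeta$. The factor $\Theta$ is highly regular for $\max(M',k)$. In particular, each of its atoms has measure between $2/(3|X|)$ and $4/(3|X|)$.

Let $E$ be the set of points at which $f_\Xi$ and $f_\Theta$ are more than $\zeta/2$ apart. By (iii), its measure is at most $4/(\zeta^2\cH(M))$. Call an atom of $\Theta$ \emph{bad} if more than a $1/(4k)$ fraction of it lies in $E$. The fraction of atoms that are bad is at most
\[
\frac{32k}{\zeta^2\cH(M)}\le\frac1{4N(M)}.
\]

\paragraph{Cleanup.}
For $b\in X$, let $L(b)$ be the set of colors $c$ with $f_\Theta^c\ge\zeta$ on the atom $b$. This list is nonempty, since $\zeta\le1/R$. Take $\sigma:V\to X$ from Lemma~\ref{lem:lift} with $\varphi=\Phi$. Define $g(x)=f(x)$ if $f(x)\in L(\sigma(x))$. Otherwise let $g(x)$ be any element of $L(\sigma(x))$.

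For fixed $x$, the value $\sigma(x)$ is uniform among the $\Theta$-atoms inside the $\Phi$-atom of $x$. Its law is at most twice the law of $\Theta(x')$, where $x'$ is uniform in that $\Phi$-atom. So the expected distance between $f$ and $g$ is at most
\[
2\sum_c\E_{x'}f_\Phi^c(x')\,\mathbf 1[f_\Theta^c(x')<\zeta]\le2R\zeta+2\sum_c\|f_\Phi^c-f_\Theta^c\|_1\le2R\zeta+2\sqrt{R/M_0}\le\eps/2.
\]
The distance therefore exceeds $\eps$ with probability at most $1/2$. By Lemma~\ref{lem:lift}(iii), $\sigma(V)$ contains a bad atom with probability at most $1/4$. Fix a $\sigma$ for which neither event occurs. Then $g$ is not $\cA$-free.

\paragraph{Locating a violated constraint.}
Consider the template with $Y=\sigma(V)$, with $\mathcal S=\{\sigma\circ A:A\in\Aff_{d+1}(V)\}$, and with the lists $L$. It has size at most $N(M)$. If $g$ displays a constraint at $A$, then the template admits that constraint through the map $\sigma\circ A$. So it admits a member $(y_1,\dots,y_m;c_1,\dots,c_m)$ of $\cA$ with $\ell<m\le k$, through some map $u:\F^\ell\to Y$.

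The rules involve only affine maps from spaces of dimension at most $d+1$, so $u$ is consistent. None of its values is bad, and $c_i\in L(u(y_i))$ for all $i$.

\paragraph{The main analysis.}
Let $Z=|Z_\ell|\le p^{M'p^k}$ be the number of tuples of free coordinates of $\Theta$ on $\F^\ell$. Apply Theorem~\ref{thm:equi} with $\tau=1/(100kZ)$. By part (a),
\[
\Pr_A[\Theta\circ A=u]\ge\frac5{6Z}.
\]
Fix $i$, move the origin of $\F^\ell$ to $y_i$, and apply part (b) with $\ell'=0$. Since the atom $u(y_i)$ is not bad,
\[
\Pr_A[\Theta\circ A=u,\ Ay_i\in E]\le\frac1{4k}\Big(\frac1{|X|}+\tau\Big)\Big(\frac{|X|}Z+\tau\Big)+\tau\le\frac1{3kZ}.
\]
Thus, with probability at least $1/(2Z)$, we have $\Theta\circ A=u$ and no $Ay_i$ lies in $E$. In that event $f_\Xi^{c_i}(Ay_i)\ge\zeta/2$ for all $i$. The functions $f_\Xi^c$ are nonnegative, so
\[
\E_A\prod_{i=1}^mf_\Xi^{c_i}(Ay_i)\ge\frac{(\zeta/2)^k}{2Z}.
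\]
The constraint has complexity at most $d$. By Lemma~\ref{lem:count} and (iv), replacing the functions $f_\Xi^{c_i}$ by $f^{c_i}$ one at a time changes this average by at most $k/\cH(M')$ in total. For our choice of $\cF$, this is at most $(\zeta/2)^k/(4Z)$. Hence the density of the constraint in $f$ is at least
\[
\tfrac14(\zeta/2)^k\,p^{-M'p^k}.
\]
Finally, $M'\le D_0(64R\lceil1/\eps\rceil^2)$ and $1/\zeta\le k\le\kappa(N(M'))$. So the size of the constraint and the reciprocal of its density are both at most $D(\lceil1/\eps\rceil)$, for a function $D$ of the stated kind.
\end{proof}

\end{document}
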